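\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\arccot}{arccot}

\title[Nonlinear stability of periodic sine-Gordon waves]{On the nonlinear and asymptotic stability of periodic sine-Gordon traveling waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

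\begin{document}

\begin{abstract}
We determine the nonlinear stability of every periodic traveling wave of the sine-Gordon equation under localized perturbations on the line. Subluminal rotational waves are Lyapunov stable in the supremum norm, without any modulation: a small perturbation of size $\eps$ in $L^1\cap L^2$-based norms remains of size $O(\eps)$ for all time. These waves are also asymptotically stable. Along all but countably many rays $x=vt$ the solution converges to a translate of the wave, and we compute the shift. Waves of the other three types are nonlinearly unstable, even locally and modulo translations.
\end{abstract}

\maketitle

\section{Introduction}

The sine-Gordon equation
\begin{equation}\label{eq:sg}
u_{tt}-u_{xx}+\sin u=0,\qquad (x,t)\in\R^2,
\end{equation}
governs, among other things, chains of coupled pendula and the magnetic flux in long Josephson junctions. We ask what happens to one of its periodic traveling waves after a localized disturbance.

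A traveling wave $u=f(z)$, $z=x-ct$, with speed $c\neq\pm1$ solves the pendulum equation $(c^2-1)f''+\sin f=0$, so that
\begin{equation}\label{eq:pend}
\tfrac12(c^2-1)f'^2+1-\cos f=E
\end{equation}
is constant. Apart from equilibria and separatrices, $f$ is periodic modulo $2\pi$. We denote its fundamental period by $T$.

\begin{definition}[Types of periodic traveling waves]
The wave is \emph{subluminal} if $c^2<1$ and \emph{superluminal} if $c^2>1$. It is \emph{librational} if $f$ is bounded and \emph{rotational} otherwise.
\end{definition}

Linearizing about $f$ and looking for solutions $p(z)e^{\lambda t}$ gives
\begin{equation}\label{eq:P}
(c^2-1)p''-2c\lambda p'+(\lambda^2+\cos f)p=0 .
\end{equation}
Jones, Marangell, Miller and Plaza \cite[Theorem 1.9]{JMMP1} proved that \eqref{eq:P} has a nonzero bounded solution for some $\lambda$ with $\Re\lambda>0$ if and only if $f$ is not subluminal rotational. They pointed out that nonlinear stability is a further problem, and this is the problem treated here.

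\begin{definition}[Localized perturbations]
A \emph{localized perturbation} of $f$ is a pair $(w_0,w_1)$ of real functions whose size
\[
\eps:=\|w_0\|_{W^{1,1}(\R)}+\|w_0\|_{H^1(\R)}+\|w_1\|_{L^1(\R)}+\|w_1\|_{L^2(\R)}
\]
is finite. The \emph{perturbed wave} is the solution of \eqref{eq:sg} with $u(\cdot,0)=f+w_0$ and $u_t(\cdot,0)=-cf'+w_1$.
\end{definition}

Since the nonlinearity is globally Lipschitz, the perturbed wave exists for all time and is unique in the class $u-f(x-ct)\in C(\R;H^1)\cap C^1(\R;L^2)$. Our main result is the following.

\begin{theorem}\label{th:main}
If $f$ is a subluminal rotational wave, there are $\eps_0,C>0$ such that \textup{(a)} and \textup{(b)} hold whenever $\eps\le\eps_0$.
\begin{enumerate}
\item[(a)] \textup{(Lyapunov stability.)} We have
\[
\sup_{(x,t)\in\R^2}|u(x,t)-f(x-ct)|\le C\eps .
\]
Moreover $u=f(x-ct+\varphi(x,t))$, where $\|\varphi_x\|_{L^2(\R)}+\|\varphi_t\|_{L^2(\R)}\le C\eps$ for all $t$.
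\item[(b)] \textup{(Asymptotic stability.)} There are an at most countable set $\cV\subset(-1,1)$ with $c\notin\overline{\cV}$ and a continuous function $\varphi_\infty:\R\setminus\cV\to[-C\eps,C\eps]$ such that, for every compact $K\subset\R\setminus\cV$,
\[
\lim_{t\to\infty}\ \sup_{x/t\in K}\big|u(x,t)-f\big(x-ct+\varphi_\infty(x/t)\big)\big|=0 .
\]
In particular $u(z+ct,t)\to f(z+\varphi_\infty(c))$ locally uniformly in $z$.
\end{enumerate}
If $f$ is of any of the other three types, the following holds instead.
\begin{enumerate}
\item[(c)] \textup{(Instability.)} There are $\eps_*,L>0$ such that, for every $n$, there exist $w_0,w_1\in C_c^\infty(\R)$ arbitrarily small in $W^{n,1}(\R)$, a time $t_*>0$ and an interval $I$ of length $L$ with
\[
\inf_{s\in\R}\|u(\cdot,t_*)-f(\cdot+s)\|_{L^\infty(I)}\ge\eps_* .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Part (a) fails if $L^1$ is replaced by $L^p$ for any $p>1$, and the function $\varphi_\infty$ in (b) is never constant unless $w_0=w_1=0$; see \S\ref{sec:sharp}. The set $\cV$ consists of the speeds of the solitons that the perturbation creates, and $\varphi_\infty$ is given by \eqref{eq:shift}. We do not describe the solution along the rays in $\cV$, and we obtain no rate of convergence.
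\end{remark}

The spectral classification was first stated by Scott \cite{Scott} and was proved in \cite{JMMP1}. It was extended to other Klein-Gordon equations in \cite{JMMP2}, and Deconinck, McGill and Segal \cite{DMS} computed the spectrum explicitly. Angulo Pava and Plaza \cite{AP} proved orbital stability of subluminal rotational waves under periodic perturbations.

For localized perturbations of periodic waves in Hamiltonian equations, the closest stability results are those of Bukieda, Gar\'enaux and de Rijk \cite{BGR} for plane waves of the complex Klein-Gordon equation and of Bukieda and de Rijk \cite{BR} for cnoidal waves of the KdV equation. They give stability modulo a phase whose gradient stays small, in analogy with the second assertion of (a), but no bound on the phase that is uniform in time. In our setting the gradient estimate is elementary, and the difficulty lies in the phase itself. Asymptotics with a ray-dependent shift were discovered by Kamvissis and Teschl \cite{KT} for the periodic Toda lattice. They have been derived by nonlinear steepest descent for KdV \cite{MT} and for other integrable equations, for instance in \cite{FLY}. We know of no earlier result of this kind for \eqref{eq:sg}. Our data need not have any moments and may create infinitely many solitons, and we do not use steepest descent.

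Several ideas in the proof are borrowed. The energy identity is Bogomolny's completion of the square \cite{Bog}. The use of Hardy spaces adapts the approach of Peherstorfer and Yuditskii \cite{PY} to Szeg\H{o} asymptotics. Showing that limit points are reflectionless, and then classifying them, is in the spirit of Remling \cite{Rem}. On the circle, the passage from spectral to nonlinear instability is a standard argument. For localized perturbations in other dispersive models see \cite{JLL}.

In \S\ref{sec:scatt} we set up scattering theory on the background of a subluminal rotational wave. In \S\ref{sec:fund} we locate the eigenvalues and bound the Jost solutions uniformly in space and time. Theorem~\ref{th:main} is proved in \S\ref{sec:stab}, and its sharpness is discussed in \S\ref{sec:sharp}. An appendix contains an estimate for an oscillatory integral.

\section{The Scattering Problem}\label{sec:scatt}

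Except in \S\ref{sec:inst}, $f$ is subluminal rotational and $\eps$ is small. Constants depend only on $f$ unless indicated. By the symmetries of \eqref{eq:sg} we may assume that $f'>0$ and $f(0)=0$.

\subsection{The phase and the energy}
Let $c=\tanh\eta$ and $\delta=\sqrt{-2E}>0$, and put
\[
X=x\cosh\eta-t\sinh\eta,\qquad S=t\cosh\eta-x\sinh\eta,\qquad W(u)=\sqrt{2-2\cos u+\delta^2}.
\]
Then \eqref{eq:sg} reads $u_{XX}-u_{SS}=\sin u$. By \eqref{eq:pend}, $f(x-ct)=f_0(X)$, where $f_0'=W(f_0)$ and $f_0(0)=0$. Since $f_0$ is a bi-Lipschitz diffeomorphism of $\R$, we can write
\[
u=f_0(\theta),\qquad \theta=X+\psi,\qquad |\psi|\asymp|u-f_0(X)| .
\]
The phase in Theorem~\ref{th:main} is $\varphi=\psi/\cosh\eta$. With $W=W(u)$ we have $u_S=W\psi_S$ and $u_X-W=W\psi_X$. Set $V=|w_0|+|w_0'|+|w_1|$.

\begin{lemma}\label{lem:energy}
We have $|\nabla\psi(x,0)|\le CV(x)$, and $\|\nabla\psi(\cdot,t)\|_{L^2}\le C\eps$ for all $t$. Here $\nabla$ is the space-time gradient.
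\end{lemma}

\begin{proof}
The first bound follows from $\nabla\psi=\nabla u/W(u)-\nabla f_0/W(f_0)$. Since $WW'=\sin u$, smooth solutions satisfy
\[
\tfrac12\partial_S\big(u_S^2+(u_X-W)^2\big)=\partial_X\big(u_S(u_X-W)\big).
\]
Hence $\int W^2(\psi_X^2+\psi_S^2-2c\psi_X\psi_S)\,dx$ is independent of $t$, and by approximation this holds for all perturbed waves. The integrand is comparable to $|\nabla\psi|^2$.
\end{proof}

The \emph{truncation} $u^{(m)}$ is obtained by multiplying $(w_0,w_1)$ by $\chi_0(x/m)$, where $\chi_0\in C_c^\infty$ equals $1$ on $[-1,1]$. It satisfies Lemma~\ref{lem:energy} uniformly in $m\ge1$, with the same $V$, and it agrees with $u$ for $|x|+|t|\le m$.

\subsection{Floquet theory for the Lax pair}
Let
\[
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad \sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad K_\pm=e^{\pm uJ/2}\sigma_3,\quad D_\pm=\partial_X\pm\partial_S .
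\]
The matrices $K_\pm$ are symmetric and anticommute with $J$. They satisfy $K_\pm^2=I$ and $K_+K_-=e^{uJ}$. Equation \eqref{eq:sg} is the compatibility condition of the Lax pair (cf.\ \cite{AKNS})
\begin{equation}\label{eq:lax}
D_\pm\Phi=L_\pm\Phi,\qquad L_\pm=\pm\tfrac14(D_\pm u)J+\tfrac12a^{\pm1}K_\mp,\qquad a\in\C\setminus\{0\}.
\end{equation}
Written as equations for $D_\pm(e^{\mp uJ/4}\Phi)$, these contain no derivatives of $u$. Integration along characteristics therefore shows that the fundamental matrix depends continuously on $u$ in the locally uniform topology. In particular it exists for the solutions we consider. It is analytic in $a$, real for real $a$, and unitary for imaginary $a$. Put
\[
U=aK_-+a^{-1}K_+,\qquad N=WJ+aK_--a^{-1}K_+,\qquad \mu=a-a^{-1}.
\]
Then \eqref{eq:lax} is equivalent to
\begin{equation}\label{eq:lax2}
4\Phi_X=(U+W\psi_SJ)\Phi,\qquad 4\Phi_S=(N+W\psi_XJ)\Phi,
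\end{equation}
and
\begin{equation}\label{eq:traces}
N^2=(\mu^2-\delta^2)I,\qquad \tr(NJ)=-2W,\qquad \tr(NU)=2(a^2-a^{-2}).
\end{equation}

Let $a_0>1$ solve $a_0-a_0^{-1}=\delta$, and let $\Omega=\{\Re a>0\}\setminus[a_0^{-1},a_0]$. On $\Omega$ define the conformal coordinate $\zeta$, with $|\zeta|>1$, and the function $\nu=\sqrt{\mu^2-\delta^2}$ by
\[
\mu=\tfrac\delta2(\zeta+\zeta^{-1}),\qquad \nu=\tfrac\delta2(\zeta-\zeta^{-1}).
\]
The domain $\Omega$ is conformally an annulus, with boundary $\Gamma=\Gamma_1\cup\Gamma_2$. Here $\Gamma_1=\{|\zeta|=1\}$ consists of the two sides of the slit, and $\Gamma_2$ is the extended imaginary $a$-axis, on which $\zeta$ is imaginary. Near $\Gamma_1$ we always use the coordinate $\zeta$. We call $\zeta=\pm1$ the \emph{edges}, and set $d=|1-\zeta^{-2}|$. Pointwise statements on $\Gamma_2$ exclude $a=0,\infty$.

For $u=f_0(X)$ let $\Psi_\pm(X,S)$ be the solutions of \eqref{eq:lax2} with $\Psi_\pm(0,0)=(\zeta^{\pm1},1)^\top$. These vectors span the eigenspaces of $N$ at the origin for the eigenvalues $\pm\nu$. Compatibility gives $4N_X=[U,N]$, so $N\Psi_\pm=\pm\nu\Psi_\pm$ everywhere. Define $T_0$ by $f_0(T_0)=8\pi$. This is twice a period of the coefficients, and it follows that
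\[
\Psi_\pm=e^{\pm\Lambda}e_\pm(X),\qquad \Lambda=\kappa X+\tfrac14\nu S=kx+\omega t,
\]
where $e_\pm$ is $T_0$-periodic and
\[
k=\kappa\cosh\eta-\tfrac14\nu\sinh\eta,\qquad \omega=\tfrac14\nu\cosh\eta-\kappa\sinh\eta .
\]
The multiplier $e^{\kappa T_0}$ is single-valued on $\Omega$ and continues analytically across $\Gamma$. The exponent $\kappa$ is determined modulo $2\pi i/T_0$. At an edge $\Psi_+=\Psi_-$, so the multiplier over $T_0/2$ is $\pm1$. Near each edge we can and do take the branch of $\kappa$ that vanishes there.

On $\Gamma_1$ let $\cC\Phi=\overline\Phi$ and $\tau=1$. On $\Gamma_2$ let $\cC\Phi=J\overline\Phi$ and $\tau=-\zeta$. The map $\cC$ takes solutions of \eqref{eq:lax} to solutions, and the values at the origin show that
\begin{equation}\label{eq:conj}
\Psi_\pm=\tau^{\pm1}\cC\Psi_\mp\quad\text{on }\Gamma .
\end{equation}

\begin{lemma}\label{lem:floquet}
\begin{enumerate}
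\item[(i)] For a suitable determination of $\kappa$, uniformly on $\overline\Omega$,
\[
\kappa=\tfrac14(a+a^{-1})+O(1),\quad |e_+|\asymp|\zeta|,\quad |e_-|\asymp1,\quad |e_\pm'|\le C|e_\pm| .
\]
\item[(ii)] The functions $\Re(\kappa\pm\nu/4)$, $\Re\kappa$ and $\Re k$ are positive in $\Omega$, vanish on $\Gamma$, and have positive inner normal derivative there.
\item[(iii)] For each $v\in\R$, the inner normal derivative of $\Re(vk+\omega)$ has only isolated zeros on $\Gamma\setminus\{0,\infty\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\nu=\mu+O(1)$. Also $U=N+O(1)$ as $a\to\infty$ and $U=-N+O(1)$ as $a\to0$. In both limits, therefore, $\partial_X\Psi_\pm=(\pm\frac14(a+a^{-1})+O(1))\Psi_\pm$, and (i) follows from Gronwall's inequality over one period. For other $a$ it follows by compactness.

By \eqref{eq:conj}, $\Re\kappa=\Re\nu=0$ on $\Gamma$. The harmonic functions $\Re(\kappa\pm\nu/4)=\frac12\Re a^{\pm1}+O(1)$ are bounded below and nonconstant. The minimum principle and Hopf's lemma give (ii) for them. The other two functions are positive combinations of these.

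If (iii) failed, $vk+\omega$ would be locally constant by analytic continuation, and its real part would vanish in $\Omega$. But $\Re\Lambda=\frac14\Re\big(a(X+S)+a^{-1}(X-S)\big)+O(1)$ is unbounded for any fixed $(X,S)\ne0$.
\end{proof}

\begin{definition}
We write $\Gamma(v)$ for the subset of $\Gamma\setminus\{0,\infty\}$ on which the inner normal derivative of $\Re(vk+\omega)$ is positive.
\end{definition}

By (ii), $\Gamma(v)$ increases with $v$. It is empty for $v\le-1$ and has full measure for $v\ge1$. Part (ii) also shows that $k$ is a local coordinate at each edge, positive for real $\zeta$ with $|\zeta|>1$. The involution $\zeta\mapsto1/\zeta$ changes the signs of $k$ and $\omega$ and exchanges $e_+$ and $e_-$.

\subsection{The Jost solutions}
We attach a frame to the actual phase $\theta$ of the perturbed wave. Let $F=(\zeta^{-1}e_+,e_-)$, so that $\det F=1-\zeta^{-2}$, $4F'=UF-4\kappa F\sigma_3$ and $NF=\nu F\sigma_3$. Substituting $\Phi=F(\theta)Y$ in \eqref{eq:lax2}, we find on each line $t=\mathrm{const}$ that
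\begin{equation}\label{eq:frame}
Y_x=(k\sigma_3+R)Y,\qquad R=\tfrac14W\psi_tF^{-1}JF-\psi_xF^{-1}F' .
\end{equation}
The matrix $R$ is traceless, and $|R|\le C|\nabla\psi|/d$ by Lemma~\ref{lem:floquet}. For traceless $M$ we have $(F^{-1}MF)_{11}=\tr(NM)/2\nu$. Hence \eqref{eq:traces} gives
\begin{equation}\label{eq:R11}
R_{11}=\kappa\psi_x-\frac{W^2\psi_t+(a^2-a^{-2})\psi_x}{4\nu}.
\end{equation}

\begin{definition}
For $a\in\overline\Omega$ other than $0$, $\infty$ and the edges, the \emph{Jost solutions} $\Phi_\pm$ are the solutions of \eqref{eq:lax} on $\R^2$ such that $\Phi_\pm-\Psi_\pm=o(|\Psi_\pm|)$ as $x\to\mp\infty$ on the line $t=0$. We put $\alpha=\det(\Phi_+,\Phi_-)/(\zeta-\zeta^{-1})$. This does not depend on $(x,t)$.
\end{definition}

Indeed, at $t=0$ we have $\Phi_+=\zeta e^{kx}F(\theta)Z$, where
\[
Z_1(x)=1+\int_{-\infty}^x(RZ)_1\,dy,\qquad Z_2(x)=\int_{-\infty}^xe^{-2k(x-y)}(RZ)_2\,dy,
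\]
and similarly for $\Phi_-$. These Volterra equations are solved by iteration, and $\alpha=Z_1(+\infty)$. Thus $\Phi_\pm$ and $\alpha$ are analytic in $\Omega$, real for real $a$, and continuous wherever they have been defined. They are the limits of the corresponding objects for $u^{(m)}$, locally uniformly in $a$. Comparing asymptotics and using \eqref{eq:conj}, we obtain functions $\beta_\pm$ on $\Gamma$ such that, for all $(x,t)$,
\begin{equation}\label{eq:scatt}
\Phi_\pm=\alpha\tau^{\pm1}\cC\Phi_\mp+\beta_\pm\Phi_\mp .
\end{equation}
Constancy of $\det(\Phi_\pm,\overline{\Phi_\pm})$ on $\Gamma_1$ and of $|\Phi_\pm|$ on $\Gamma_2$ gives
\begin{equation}\label{eq:unit}
|\alpha|^2-|\beta_\pm|^2=1\ \text{ on }\Gamma_1,\qquad |\alpha|^2+|\tau^{\mp1}\beta_\pm|^2=1\ \text{ on }\Gamma_2 .
\end{equation}
For $d\ge\eps$ the iteration yields
\begin{equation}\label{eq:born}
\alpha=1+O(\eps/d)\ \text{ on }\overline\Omega,\qquad
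\beta_+=\zeta\int e^{2ky}R_{21}(y,0)\,dy+O(\eps^2/d^2)\ \text{ on }\Gamma_1 .
\end{equation}

If the perturbation has compact support, so does $\psi(\cdot,t)$ for each $t$. Then $\Phi_+=\Psi_+$ to the left of that support and $\Phi_-=\Psi_-$ to the right. In this case $\Phi_\pm$ are analytic across all of $\Gamma_1$, and $\alpha$ is meromorphic there.

\section{Fundamental Properties of the Jost Solutions}\label{sec:fund}

We use the Hardy spaces $H^p(\Omega)$ of analytic functions $g$ for which $|g|^p$ has a harmonic majorant; see \cite{Duren,Fisher}. The following standard facts will be needed.
\begin{itemize}
\item A bounded sequence in $H^2$ that converges in the interior converges weakly on the boundary.
\item For $0\ne g\in H^p$, $\log|g|$ is the Poisson integral of its boundary values, minus the Green potential of the zeros, minus the Poisson integral of a nonnegative singular measure. If only the first term is present in such a representation, the function is \emph{outer}.
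\item The product of an $H^1$ function and an outer function lies in $H^1$ if its boundary values are integrable.
\item The Schwarz reflection principle holds for $H^1$ functions.
\end{itemize}

\subsection{The zeros of $\alpha$}
By \eqref{eq:born}, all zeros $\zeta_j$ of $\alpha$ in $\Omega$ lie within $C\eps$ of an edge. We write $k_j=k(\zeta_j)$, and define $C_j\neq0$ by $\Phi_+=C_j\Phi_-$ at $\zeta_j$.

\begin{lemma}\label{lem:zeros}
The zeros are real and simple, and $C_j\,\partial_k\alpha(\zeta_j)>0$. There is a function $\tilde n$ with $\int_0^\infty\tilde n(k)\,dk\le C\eps$ such that, for $u$ and all its truncations, at most $\tilde n(k)$ zeros near each edge have $k_j>k$. In particular $\sum_j(|\zeta_j|-1)\le C\eps$.
\end{lemma}

\begin{proof}
We work at $t=0$, in a fixed small neighborhood $|k|\le k_0<1$ of an edge. The matrix $\tilde F=\big(\frac{e_++e_-}{2},\frac{e_+-e_-}{2k}\big)$ is analytic in $k^2$, invertible, and real for real $k^2$. Moreover $e_\pm=\tilde F(1,\pm k)^\top$. With $\Phi=\tilde F(\theta)Y$, equation \eqref{eq:frame} becomes
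\[
Y_x=A(k^2)Y,\qquad A=\begin{pmatrix}0&1\\k^2&0\end{pmatrix}+\tilde R,\qquad |\tilde R|+|\partial_{k^2}\tilde R|\le V_1:=CV .
\]
Here $\tilde R$ is given by the formula for $R$ with $\tilde F$ in place of $F$, so it is traceless and real for real $k^2$. Let $Y^\pm$ correspond to $\Phi_\pm$. Then $\alpha=-\det(Y^+,Y^-)/2k$.

At a zero, $Y=Y^-$ decays exponentially in both directions. The equation gives $\|Y_x\|_2\le C\|Y\|_2+C\eps\|Y\|_\infty$, and hence $\|Y\|_\infty\le C\|Y\|_2$. Multiplying its first row by $\overline{Y_2}$ and integrating by parts gives $\|Y_2\|_2^2\le|k|^2\|Y_1\|_2^2+C\eps\|Y\|_\infty^2$. Thus $\|Y\|_\infty\le C\|Y_1\|_2$. It follows that
\[
0=\int\partial_x\det(Y,\overline Y)\,dx=\int\det\big((A(k^2)-A(\bar k^2))Y,\overline Y\big)dx=-(k^2-\bar k^2)\|Y_1\|_2^2(1+O(\eps)).
\]
So $k^2$ is real, and $k>0$ because $\Re k>0$. In the same way,
\[
\partial_{k^2}\det(Y^+,Y^-)=\int\det\big((\partial_{k^2}A)Y^+,Y^-\big)dx=-C_j\|Y_1\|_2^2(1+O(\eps)).
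\]
This proves the first assertion.

To count the zeros, consider a truncation supported in $[-x_1,x_1]$, and let $0<k\le k_0$. Write $Y^\pm=|Y^\pm|(\sin\vartheta_\pm,\cos\vartheta_\pm)^\top$, with $\vartheta_+(-x_1)=\arccot k$ and $\vartheta_-(x_1)=\pi-\arccot k$. Put $D(k)=\vartheta_+(x_1)-\vartheta_-(x_1)$. The zeros of $\alpha$ are the points where $D\in\pi\Z$, and the last formula says that $D'<0$ at each of them. At $k=k_0$ the Volterra equations give $\vartheta_+=\arccot k_0+O(\eps)$, so $D(k_0)\in(-\pi,0)$. Consequently, if $n\ge1$ zeros have $k_j>k$, then $D(k)>(n-1)\pi$.

Now $\partial_x\vartheta_+\le\cos^2\vartheta_+-k^2\sin^2\vartheta_++V_1$. In the variable $s$ defined by $ds=(1+V_1)\,dx$, this implies
\[
\partial_s\vartheta_+\le\cos^2\vartheta_++(\tilde V-k^2)\sin^2\vartheta_+,\qquad \tilde V=\frac{2V_1}{1+V_1}.
\]
Equality would be the Pr\"ufer equation for $-y_{ss}-\tilde Vy=-k^2y$. By comparison and Sturm's oscillation theorem, the operator $-\partial_s^2-\tilde V$ has at least $n$ eigenvalues below $-k^2$. This holds first with $\tilde V$ restricted to $|x|\le x_1$, and hence also without the restriction. Let $\tilde n(k)$ be the number of these eigenvalues. The endpoint Lieb--Thirring inequality \cite{Weidl,HLT} states that $\sum|\lambda_i|^{1/2}\le\frac12\int\tilde V\,ds$, the sum being over the negative eigenvalues. That is, $\int\tilde n\,dk\le\int V_1\,dx\le C\eps$. The bound passes from the truncations to $u$ by Hurwitz's theorem.
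\end{proof}

We now remove the zeros by setting
\[
B(\zeta)=\prod_j(\sgn\zeta_j)\frac{\zeta-\zeta_j}{\zeta_j\zeta-1},\qquad \alpha_0=\alpha/B .
\]
We have $|B|=1$ on $\Gamma_1$ away from the edges. By Lemma~\ref{lem:zeros} and \eqref{eq:born},
\begin{equation}\label{eq:B}
B=1+O(\eps/d),\qquad \alpha_0=1+O(\eps/d)\qquad\text{for }d\ge C\eps .
\end{equation}

\begin{lemma}\label{lem:outer}
The function $\alpha_0$ is outer, $1/\alpha_0$ is bounded, and $\alpha_0^{(m)}\to\alpha_0$ in $\Omega$. Moreover $\int_{\Gamma_1}\log|\alpha|\,|d\zeta|\le C\eps$.
\end{lemma}

\begin{proof}
For a truncation there are finitely many zeros, and by \eqref{eq:unit} the function $1/\alpha_0^{(m)}$ is analytic and at most $1$ in modulus on $\Gamma_1$. By \eqref{eq:B} and the maximum principle, $|1/\alpha_0^{(m)}|\le2$ in $\Omega$. The bound $\sum_{k_j\le s}k_j\le2\int_0^s\tilde n\,dk$ is uniform in $m$, so $B^{(m)}\to B$. Hence $\alpha_0^{(m)}\to\alpha_0$ and $|1/\alpha_0|\le2$.

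Away from the edges $\alpha_0$ is bounded above and below. So the singular measure of $1/\alpha_0$ can only consist of atoms at the edges. An atom would force $\log|\alpha_0|\ge c_1/d$, for some $c_1>0$, along a ray that approaches the edge at angle $\pi/4$ to the real axis. On such a ray
\[
\big|\log|B|\big|\le C\eps+C\sum_j\min(k_j/d,\,d/k_j)=o(1/d)
\]
by dominated convergence. Using the Volterra equations only on $|x|>r$, we also have $|\alpha|\le C_rd^{-1}\exp\big(Cd^{-1}\int_{|x|>r}V\big)$ near the edges, for every $r$. Thus $\log|\alpha_0|\le o(1/d)$ on the ray, and there is no atom.

The last assertion follows from Poisson's formula for $\log|\alpha_0|$ at a fixed point of $\Omega$, together with \eqref{eq:B}.
\end{proof}

\subsection{Bounds that are uniform in space and time}
On $\Gamma_1$ away from the edges, $\Psi_+$ and $\Psi_-=\overline{\Psi_+}$ are independent. So $\ell\cdot e_\pm\neq0$ there for every real vector $\ell\neq0$. At each edge only one direction of $\ell$ has to be avoided. By compactness there are $r_0>1$ and $c_0>0$ with the following property. The ring $1<|\zeta|\le r_0$ lies in $\Omega$, and for every $\theta$ there is an orthonormal basis of $\R^2$ whose two members $\ell$ satisfy
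\[
|\ell\cdot e_\pm(\theta)|\ge c_0\qquad\text{for }1\le|\zeta|\le r_0 .
\]
We take $\eps$ so small that all the $\zeta_j$ lie well inside this ring. We write $\langle\cdot\rangle$ and $\|\cdot\|$ for the mean and the normalized $L^2$ norm on $\Gamma_1$.

Suppose that the perturbation has compact support. Fix a point $(x,t)$, take $\ell$ as above for $\theta=\theta(x,t)$, and define
\[
y_\pm=\frac{\ell\cdot\Phi_\pm(x,t)}{\ell\cdot\Psi_\pm(\theta,S)},\qquad
\varpi=\frac{\ell\cdot\Psi_-(\theta,S)}{\ell\cdot\Psi_+(\theta,S)},
\]
\[
P=\int_{-\infty}^xW^2\psi_t\,dy,\qquad h=-\frac{P+(a^2-a^{-2})\psi}{4\nu}.
\]
The functions $y_\pm$ are analytic on the closed ring. On $\Gamma_1$ we have $|\varpi|=1$, and \eqref{eq:scatt} gives
\begin{equation}\label{eq:yscatt}
y_+=\alpha\overline{y_-}+\beta_+\varpi y_- .
\end{equation}

\begin{lemma}\label{lem:key}
For compactly supported perturbations, uniformly in $(x,t)$,
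\begin{gather}
y_\pm=e^{\pm h}(1+O(\eps))\quad\text{on }|\zeta|=r_0,\label{eq:outercircle}\\
\|y_+/\alpha\|^2+\|y_-/\alpha\|^2\le2+C\eps .\label{eq:norm}
\end{gather}
\end{lemma}

\begin{proof}
On $|\zeta|=r_0$, $\Re k$ is bounded below, and $\|R(\cdot,t)\|_{L^2}\le C\eps$ by Lemma~\ref{lem:energy}. Write $\Phi_+=\zeta F(\theta)Y$. The ratio $q=Y_2/Y_1$ vanishes far to the left and solves
\[
q_x=-2kq+R_{21}-2R_{11}q-R_{12}q^2 .
\]
As long as $|q|\le1$, it is bounded by $C\int_{-\infty}^xe^{-2(x-y)\Re k}|R|\,dy$. Hence $\|q\|_{L^\infty}+\|q\|_{L^2}\le C\eps$. Since $(\log Y_1)_x=k+R_{11}+R_{12}q$, formula \eqref{eq:R11} gives $Y_1=\exp(\Lambda(\theta,S)+h+O(\eps^2))$. This proves \eqref{eq:outercircle} for $y_+$.

The same Riccati argument from the right shows that $\Phi_-$ is a multiple of $e_-(\theta)+O(\eps)$. Taking the determinant, we get $y_+y_-/\alpha=1+O(\eps)$ on $|\zeta|=r_0$. As $\alpha=1+O(\eps)$ there, \eqref{eq:outercircle} follows for $y_-$.

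On $\Gamma_1$, \eqref{eq:yscatt} and \eqref{eq:unit} give
\[
2\Re(y_+y_-/\alpha)=|y_+/\alpha|^2+|y_-/\alpha|^2 .
\]
The form $(y_+y_-/\alpha)\,d\zeta/\zeta$ is analytic on the closed ring except at the $\zeta_j$, where its residue is
\[
\frac{C_j}{\partial_k\alpha}\cdot\frac{(\ell\cdot\Phi_-)^2}{(\ell\cdot e_+)(\ell\cdot e_-)}\cdot\frac{d\log\zeta}{dk}.
\]
The first factor is positive by Lemma~\ref{lem:zeros}, and so is the last. The numbers $\ell\cdot e_\pm$ are real, do not vanish, and agree at the edge, so the middle factor is nonnegative. Therefore $\Re\langle y_+y_-/\alpha\rangle$ is at most the real part of the mean over $|\zeta|=r_0$, which is $1+O(\eps)$.
\end{proof}

\begin{lemma}[Uniform Hardy bound]\label{lem:hardy}
For every small localized perturbation and every $(x,t)$, the functions
\[
\big|e^{-\Lambda}\Phi_+/(\zeta\alpha_0)\big|^2\qquad\text{and}\qquad\big|e^{\Lambda}\Phi_-/\alpha_0\big|^2
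\]
have harmonic majorants in $\Omega$ that are at most $C$ wherever $|\zeta|\ge r_0$.
\end{lemma}

\begin{proof}
Consider first a truncation. The two functions are subharmonic. They are bounded, for the moment with a bound depending on $(x,t)$ and $m$. Indeed, the coefficient matrix of \eqref{eq:lax} in the $x$-direction is $\frac14(u_tJ+ae^{-\eta}K_-+a^{-1}e^\eta K_+)$. Its Hermitian part has norm at most $\Re k+C$, and we can integrate from the end of the support of $\psi(\cdot,t)$.

On $\Gamma_2$ both functions are at most $C$, by unitarity and \eqref{eq:B}. On $\Gamma_1$ their means are at most $C$, by \eqref{eq:norm} applied to both vectors $\ell$. The Poisson integrals of the boundary values are therefore majorants of the required kind. The general case follows from Lemma~\ref{lem:outer} and Harnack's theorem.
\end{proof}

\section{Nonlinear Stability and Instability of Periodic Traveling Waves}\label{sec:stab}

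Part (a) of Theorem~\ref{th:main} follows from Lemmas~\ref{lem:energy} and \ref{lem:lyap}. Parts (b) and (c) are proved in Lemmas~\ref{lem:asym} and \ref{lem:inst}.

\subsection{Stability}

\begin{lemma}[Lyapunov stability of subluminal rotational waves]\label{lem:lyap}
We have $|\psi(x,t)|\le C\eps$ for all $(x,t)$.
\end{lemma}

\begin{proof}
It suffices to treat truncations. We first obtain the bound $C\sqrt\eps$ and then improve it.

Let $\gamma=\frac14\sqrt{\delta^2+4}$ and write $h=h_1+h_2$, where
\[
h_1=-\frac{P}{4\nu}-\gamma\psi\frac\mu\nu,\qquad h_2=-\psi\mu\,\frac{a+a^{-1}-4\gamma}{4\nu}.
\]
Since $(a+a^{-1})^2=16\gamma^2+\nu^2$, the function $h_2$ is analytic on the closed ring, imaginary on $\Gamma_1$, and $O(|\psi|d)$. The function $h_1$ is analytic for all $|\zeta|>1$, and $h_1=-\gamma\psi-P/(2\delta\zeta)+O(\zeta^{-2})$ at infinity.

Put $A_\pm=e^{\mp h_2}y_\pm/\alpha_0$, and suppose that $|P|+|\psi|\le1$ at the point $(x,t)$. The $A_\pm$ are analytic on the closed ring. By \eqref{eq:outercircle} and \eqref{eq:B} they equal $e^{\pm h_1}+O(\eps)$ on $|\zeta|=r_0$. Cauchy's theorem gives
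\begin{equation}\label{eq:means}
\langle A_\pm\rangle=e^{\mp\gamma\psi}+O(\eps),\qquad \langle\zeta A_+\rangle=-\frac{P}{2\delta}e^{-\gamma\psi}+O(\eps).
\end{equation}
Since $|A_\pm|=|y_\pm/\alpha|$ on $\Gamma_1$, \eqref{eq:norm} implies
\begin{equation}\label{eq:close}
\|A_+-1\|^2+\|A_--1\|^2\le4-4\cosh\gamma\psi+C\eps\le C\eps .
\end{equation}
By \eqref{eq:means} it follows that $|P|+|\psi|\le C\sqrt\eps$. For fixed $t$, the functions $P$ and $\psi$ are continuous in $x$ and vanish far to the left. Hence the supposition $|P|+|\psi|\le1$ holds everywhere.

Now let $\chi=B/\alpha_0$. On $\Gamma_1$, \eqref{eq:yscatt} becomes
\[
\overline\chi A_+=\overline{A_-}+\rho A_-,\qquad \rho=\beta_+\varpi e^{-2h_2}\overline\chi .
\]
Here $|\chi|\le1$ and $|\rho|\le1$ by \eqref{eq:unit}. With \eqref{eq:born} and \eqref{eq:B} this gives $|\chi-1|+|\rho|\le C\min(1,\eps/d)$, so $\|\chi-1\|+\|\rho\|\le C\sqrt\eps$. Moving the contour to $|\zeta|=r_0$ gives $\langle\chi\rangle=1+O(\eps)$. We take means and use \eqref{eq:means}, \eqref{eq:close} and the Cauchy--Schwarz inequality. The result is
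\begin{equation}\label{eq:sinh}
-2\sinh\gamma\psi=\langle\rho\rangle+O(\eps).
\end{equation}

It remains to show that $\langle\rho\rangle=O(\eps)$. Near an edge, parametrize $\Gamma_1$ by $k=i\xi$. Then $\omega=i\phi(\xi)$, where $\phi$ is real, odd and analytic. Let $\xi_0$ be small and fixed. Only the arcs $C\eps<|\xi|<\xi_0$ near the two edges can contribute more than $O(\eps)$.

On these arcs $\xi\zeta R_{21}(y,0)=b(y)+O(|\xi|V(y))$, where $b$ is independent of $\xi$ and $|b|\le CV$. Since $|\psi|\le1$, we also have $\varpi e^{-2h_2}=e^{-2(kx+\omega t)}(1+O(\xi))$. Finally $\overline\chi=1+O(\eps/|\xi|)$. By \eqref{eq:born},
\[
\rho=\frac1\xi\int b(y)\,e^{2i(\xi(y-x)-t\phi(\xi))}\,dy+O\Big(\eps+\frac{\eps^2}{\xi^2}\Big).
\]
Arc length is $(\mathrm{const}+O(\xi))\,d\xi$, and the error terms integrate to $O(\eps)$. By Fubini's theorem and \eqref{eq:osc} in the Appendix, the main term contributes at most $C\|b\|_{L^1}\le C\eps$, uniformly in $(x,t)$. The lemma follows from \eqref{eq:sinh}.
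\end{proof}

\subsection{Asymptotic stability}
The next lemma will identify the limit points of the perturbed wave.

\begin{lemma}[Rigidity]\label{lem:rigid}
Let $u_*\in H^1_{\rm loc}(\R^2)$ be continuous, with $u_*-f_0(X)$ bounded. Let $G_\pm$ be solutions of \eqref{eq:lax} for $u_*$ that are analytic in $a\in\Omega$ and real for real $a$. Assume the following.
\begin{enumerate}
\item[(i)] $\det(G_+,G_-)=(\zeta-\zeta^{-1})\alpha$, and $G_\pm$ satisfy the bounds of Lemma~\ref{lem:hardy} at every $(X,S)$.
\item[(ii)] At each zero of $\alpha$, one of $G_\pm$ vanishes.
\item[(iii)] At almost every point of $\Gamma$, one of the two relations $G_\pm=\alpha\tau^{\pm1}\cC G_\mp$ holds.
\end{enumerate}
Then $u_*=f_0(X+\psi_*)$ for a constant $\psi_*$, and $G_\pm=g_\pm(a)\Psi_\pm(X+\psi_*,S)$, where $g_+g_-=\alpha$.
\end{lemma}

\begin{proof}
Fix $(X,S)$ and put $Q=(G_+G_-^\top+G_-G_+^\top)/\alpha$. By (i) and (ii), $Q/(\zeta\alpha_0)\in H^1(\Omega)$, and $|Q|\le C|\zeta|$ for $|\zeta|\ge r_0$. On $\Gamma_1$, (iii) gives $Q=2\Re(\overline{G_\mp}G_\mp^\top)$ and $|G_\mp|=|G_\pm/\alpha_0|$, for one choice of sign at each point. So the boundary values are real and integrable. As $\alpha_0$ is outer, $Q/\zeta\in H^1(\Omega)$, and $Q$ extends across $\Gamma_1$ by reflection. Since $Q$ is real for real $\zeta$, the extension satisfies $Q(1/\zeta)=Q(\zeta)$. Hence $Q$ is analytic in the whole half-plane $\Re a>0$.

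On $\Gamma_2$, where $\tau$ is imaginary, (iii) gives $Q=J\overline QJ^{-1}$. A second reflection extends $Q$ to $\C\setminus\{0\}$, with $Q(-a)=JQ(a)J^{-1}$ and $|Q|\le C(|a|+|a|^{-1})$. Therefore the traceless matrix $\cN=\frac\delta2QJ$ has the form
\[
\cN=n_0J+aM_--a^{-1}M_+,
\]
with $n_0$ real and $M_\pm$ real, symmetric and traceless.

By the determinant condition, $\cN G_\pm=\pm\nu G_\pm$. Hence $\cN^2=(\mu^2-\delta^2)I$ and $D_\pm\cN=[L_\pm,\cN]$. The first identity gives $M_\pm^2=I$. The coefficients of $a^{\pm2}$ in the second give $[K_\mp,M_\mp]=0$. So $M_\pm=s_\pm K_\pm$ with signs $s_\pm$, which are constant by continuity. The coefficients of $a^{\pm1}$ in the second identity and of $a^0$ in the first now give
\[
n_0=s_-D_+u_*=s_+D_-u_*,\qquad n_0^2+2s_+s_-\cos u_*=2+\delta^2 .
\]
If $s_+=-s_-$, then $\partial_Xu_*=0$, which contradicts the boundedness of $u_*-f_0(X)$. So $\partial_Su_*=0$, and the continuous function $\partial_Xu_*$ equals $\pm W(u_*)$. Boundedness selects the plus sign, and $u_*=f_0(X+\psi_*)$.

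Finally, (i) gives $|G_\pm|\le C_ae^{\pm\Re\Lambda}$ on $\R^2$. Since $\Re\kappa>0$, $G_\pm$ is a multiple of $\Psi_\pm(X+\psi_*,S)$.
\end{proof}

Define the \emph{soliton speeds} $v_j=-\omega(\zeta_j)/k(\zeta_j)$, and let $\cV=\{v_j\}$. Lemma~\ref{lem:floquet}(ii) gives $|v_j|<1$. The numbers $v_j-c=-\nu(\zeta_j)/(4k_j\cosh\eta)$ are bounded away from zero, because $\nu$ and $k$ both have simple zeros at the edges.

Let $\varrho$ be the harmonic function on $\Omega$ that equals $0$ on $\Gamma_1$ and $1$ on $\Gamma_2$. Let $\Pi$ be the outward flux of $\Re\kappa$ through $|\zeta|=r_0$. It is positive by Lemma~\ref{lem:floquet}(ii). We set
\begin{equation}\label{eq:shift}
\psi_\infty(v)=\frac1\Pi\Big(2\pi\sum_{v_j<v}\varrho(\zeta_j)-\int_{\Gamma(v)}\big|\log|\alpha|\big|\,|\partial_n\varrho|\,ds\Big),\qquad
\varphi_\infty=\frac{\psi_\infty}{\cosh\eta}.
\end{equation}
By Lemmas~\ref{lem:zeros} and \ref{lem:outer} and by \eqref{eq:born}, both terms are $O(\eps)$. The integral is continuous in $v$ by Lemma~\ref{lem:floquet}(iii), and the sum is continuous off $\cV$.

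\begin{lemma}[Asymptotic stability of subluminal rotational waves]\label{lem:asym}
If $t_n\to\infty$ and $x_n/t_n\to v\in\R\setminus\cV$, then $\psi(x_n,t_n)\to\psi_\infty(v)$. Consequently Theorem~\ref{th:main}\textup{(b)} holds.
\end{lemma}

\begin{proof}
We will show that every subsequence has a further subsequence along which the translates of $\psi$ converge locally uniformly to the constant $\psi_\infty(v)$. We may therefore move the points by a bounded amount, so that their coordinates $(X_n,S_n)$ satisfy $X_n\in T_0\Z$. With $\Lambda_n=kx_n+\omega t_n$, the function $e^{\Lambda_n}$ is then single-valued. Put
\[
u_n=u(\cdot+X_n,\cdot+S_n)-f_0(X_n),\qquad G^n_\pm=e^{\mp\Lambda_n}\Phi_\pm(\cdot+X_n,\cdot+S_n).
\]
Since $f_0(X_n)\in8\pi\Z$, the $G^n_\pm$ solve \eqref{eq:lax} for $u_n$.

By Lemmas~\ref{lem:energy} and \ref{lem:lyap}, a subsequence of $u_n$ converges locally uniformly, and weakly in $H^1_{\rm loc}$, to some $u_*$ with $|u_*-f_0(X)|\le C\eps$. By Lemma~\ref{lem:hardy}, $G^n_+/(\zeta\alpha_0)$ and $G^n_-/\alpha_0$, evaluated at the origin, are bounded in $H^2(\Omega)$. We may assume that they converge weakly. The fundamental matrices also converge, so $G^n_\pm\to G_\pm$, where $G_\pm$ solve \eqref{eq:lax} for $u_*$ and satisfy hypothesis (i) of Lemma~\ref{lem:rigid}.

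At $\zeta_j$ we have $G^n_+=C_je^{-2\Lambda_n}G^n_-$ and $\Re\Lambda_n=k_j(x_n-v_jt_n)$. So $G_+$ vanishes at $\zeta_j$ if $v_j<v$, and $G_-$ vanishes there if $v_j>v$. This is hypothesis (ii).

On $\Gamma$, \eqref{eq:scatt} reads
\[
G^n_\pm=\alpha\tau^{\pm1}\cC G^n_\mp+\beta_\pm e^{\mp2\Lambda_n}G^n_\mp .
\]
Take a point of $\Gamma(v)$ other than an edge, and a small one-sided neighborhood $D\subset\Omega$ of it. For large $n$ we have $\Re\Lambda_n\ge c_1t_n\operatorname{dist}(\cdot,\Gamma)$ in $D$, for some $c_1>0$. Hence $e^{-2\Lambda_n}G^n_-(0,0)$ is bounded in $H^2(D)$ and tends to zero in $D$. It therefore tends weakly to zero on the boundary arc. The same argument applies, with the signs exchanged, where the normal derivative of $\Re(vk+\omega)$ is negative. By Lemma~\ref{lem:floquet}(iii) we obtain
\begin{equation}\label{eq:limitrel}
G_+=\alpha\tau\,\cC G_-\ \text{ a.e.\ on }\Gamma(v),\qquad G_-=\alpha\tau^{-1}\cC G_+\ \text{ a.e.\ on }\Gamma\setminus\Gamma(v).
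\end{equation}
This holds at the origin, and hence at all $(X,S)$ because $\cC$ preserves solutions. So Lemma~\ref{lem:rigid} applies, and $u_*=f_0(X+\psi_*)$ with $|\psi_*|\le C\eps$.

It remains to compute $\psi_*$. By \eqref{eq:conj}, \eqref{eq:limitrel} and $g_+g_-=\alpha$, we have $|g_+|=|\alpha|$ on $\Gamma(v)$ and $|g_+|=1$ almost everywhere else on $\Gamma$. The zeros of $g_+$ are the $\zeta_j$ with $v_j<v$. Put
\[
H_\pm=\log|g_\pm|\pm\psi_*\Re\kappa .
\]
By Lemma~\ref{lem:floquet}(i), $e^{H_+}\asymp|G_+(0,0)/\zeta|$ and $e^{H_-}\asymp|G_-(0,0)|$. So $e^{2H_\pm}/|\alpha_0|^2$ have harmonic majorants. As $\alpha_0$ is outer, each $H_\pm$ is the Poisson integral of its boundary values, minus a Green potential, minus the Poisson integral of a nonnegative singular measure. The sum $H_++H_-=\log|B\alpha_0|$ has no singular part, so both singular measures vanish. Thus $H_+$ is the Poisson integral of $\mathbf 1_{\Gamma(v)}\log|\alpha|$, minus the Green potential of the $\zeta_j$ with $v_j<v$.

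By Green's identity with $\varrho$, the outward flux of $H_+$ through $|\zeta|=r_0$ is
\[
\int_{\Gamma(v)}\log|\alpha|\,\partial_n\varrho\,ds+2\pi\sum_{v_j<v}\varrho(\zeta_j),
\]
where $n$ is the outer normal. This equals $\Pi\psi_\infty(v)$, since $\log|\alpha|$ and $\partial_n\varrho$ have opposite signs on both $\Gamma_1$ and $\Gamma_2$ by \eqref{eq:unit}. On the other hand $g_+$ is single-valued, so the same flux belongs to $\Pi\psi_*+2\pi\Z$. Both $\psi_*$ and $\psi_\infty(v)$ are $O(\eps)$, and therefore they are equal.

Uniform convergence on compact subsets of $\R\setminus\cV$ follows from this sequential statement and the continuity of $\psi_\infty$.
\end{proof}

\subsection{Instability}\label{sec:inst}
We prove instability on a long circle and transfer it to the line by finite speed of propagation.

\begin{lemma}[Nonlinear instability of the other three types]\label{lem:inst}
Theorem~\ref{th:main}\textup{(c)} holds.
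\end{lemma}

\begin{proof}
Let $M(\lambda)$ be the monodromy matrix of \eqref{eq:P}. By \cite{JMMP1}, $\det(M(\lambda)-e^{i\vartheta}I)$ vanishes for some real $\vartheta$ and some $\lambda$ with $\Re\lambda>0$. It is also shown there that \eqref{eq:P} has no nonzero bounded solution when $\Re\lambda$ is large. So this entire function of $\lambda$ is not identically zero. By Hurwitz's theorem we can perturb $\vartheta$ to a rational multiple of $\pi$ and keep a zero in the right half-plane. Thus \eqref{eq:P} has a nonzero $L$-periodic solution with $\Re\lambda>0$, for some multiple $L$ of $T$.

In the variables $(z,t)$, consider the pair $\mathbf w=(u-f,u_t+cf')$ in $H^1\times L^2$ of the circle $\R/L\Z$. It satisfies $\partial_t\mathbf w=\cA\mathbf w+O(\|\mathbf w\|^2)$, where
\[
\cA=c\partial_z+\begin{pmatrix}0&1\\\partial_z^2-\cos f&0\end{pmatrix}.
\]
Replacing $\cos f$ by $1$ changes $\cA$ by a compact operator and gives the generator of a unitary group. Hence $e^{\cA}$ has essential spectral radius at most $1$; see \cite[Ch.~V]{EN}. It follows that $\cA$ has an eigenvalue $\lambda$ of maximal real part $\sigma>0$, and that $\|e^{t\cA}\|\le Ce^{3\sigma t/2}$ for $t\geq0$.

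The first component $p$ of an eigenvector $\mathbf p$ solves \eqref{eq:P} and is smooth. It is not a multiple of $f'$. Otherwise $\lambda f'=2cf''$, and integration against $f'$ gives $\lambda=0$. After multiplying by $i$ if necessary, we therefore have $\Re p\notin\R f'$.

Fix a small $s_0>0$. For $t_*>0$ take $\mathbf w(0)=s_0\Re(e^{-\lambda t_*}\mathbf p)$. Duhamel's formula and a continuity argument give
\[
\big\|\mathbf w(t)-s_0\Re(e^{\lambda(t-t_*)}\mathbf p)\big\|\le Cs_0^2e^{2\sigma(t-t_*)},\qquad 0\le t\le t_*,
\]
with $C$ independent of $t_*$. At time $t_*$, then, $u=f+s_0\Re p+O(s_0^2)$ uniformly in $z$. Suppose that this is within $s_0$ of $f(\cdot+s)$ on $[0,L]$. Then $s=O(s_0)$, modulo $T$ in the librational case, and the difference is $s_0\Re p-sf'+O(s_0^2)$. Since $\Re p\notin\R f'$, the distance from $u$ to every translate is at least some $\eps_*>0$ that does not depend on $t_*$.

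The solution on an interval of length $L$ at time $t_*$ depends only on the data in an interval of length $L+2t_*$. We cut the perturbation off smoothly outside the latter. Its $W^{n,1}(\R)$ norm is then at most $C_n(1+t_*)e^{-\sigma t_*}$, which tends to zero as $t_*\to\infty$.
\end{proof}

\section{Some Results on the Sharpness of the Main Theorem}\label{sec:sharp}

We return to subluminal rotational waves. The first result shows that every nontrivial perturbation leaves a permanent trace, and it gives the exact order of growth of the $L^2$ norm. The rate $t^{1/2}$ was observed numerically in \cite{BGR}, and it was conjectured in \cite{BR} to be generic for periodic waves of Hamiltonian equations.

\begin{proposition}
For small $\eps$ and $t\ge0$ we have
\[
\|u(\cdot,t)-f(\cdot-ct)\|_{L^2(\R)}\le C\eps(1+t)^{1/2}.
\]
If $(w_0,w_1)\ne0$, then $\varphi_\infty$ is not constant, and
\[
\liminf_{t\to\infty}t^{-1/2}\|u(\cdot,t)-f(\cdot-ct)\|_{L^2(\R)}>0 .
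\]
\end{proposition}

\begin{proof}
Divide $\R$ into intervals $I_i$ of length $1+t$. Cut off the perturbation so that it is unchanged on the concentric interval $3I_i$ and vanishes outside $5I_i$. The resulting sizes satisfy $\sum\eps_i^2\le C\eps^2$. By Theorem~\ref{th:main}(a) and finite speed of propagation, $|u-f|\le C\eps_i$ on $I_i$ at time $t$. Summing the squares gives the upper bound.

Suppose that $\psi_\infty$ is constant on $\R\setminus\cV$. It vanishes for $v\le-1$, so the constant is zero. In \eqref{eq:shift} the integral is continuous and the sum has a positive jump at each $v_j$, so $\alpha$ has no zeros. Taking $v=1$ then gives $|\alpha|=1$ on $\Gamma$, and $\beta_\pm=0$ by \eqref{eq:unit}. Lemma~\ref{lem:rigid} now applies to $u$ itself, with $G_\pm=\Phi_\pm$. It shows that $\psi$ is constant, and hence zero.

For a nonzero perturbation, therefore, $\psi_\infty\ne0$ on a set of positive measure. The lower bound follows from Fatou's lemma applied to $t^{-1}\int\psi(x,t)^2\,dx=\int\psi(vt,t)^2\,dv$.
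\end{proof}

The second result shows that the integrability assumption cannot be weakened within the Lebesgue scale.

\begin{proposition}
There are smooth, compactly supported perturbations that tend to zero in $W^{1,p}\times L^p$ for every $p>1$, while $\sup_{x,t}|u(x,t)-f(x-ct)|$ stays bounded away from zero.
\end{proposition}

\begin{proof}
The period $T=\sqrt{1-c^2}\int_0^{2\pi}du/W(u)$ has nonzero derivative with respect to $\delta$. So for $c'$ near $c$ there is a smooth family of subluminal rotational waves $f_{c'}$ with speed $c'$, period $T$ and $f_{c'}(0)=0$. The difference $f_{c'}-f$ is periodic, and it is $O(|c'-c|)$ in $C^1$.

Let $c'=c+1/n$. Take the perturbation that turns the data of $f$ into those of $f_{c'}$, and cut it off so that it is unchanged for $|x|\le2n$ and vanishes for $|x|\ge3n$. Its norm in $W^{1,p}\times L^p$ is $O(n^{1/p-1})$. At $(x,t)=(cn,n)$ the unperturbed wave equals $f(0)$, whereas $u=f_{c'}(-1)\to f(-1)\ne f(0)$.
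\end{proof}

\section*{Appendix: An Oscillatory Integral}

Let $\phi$ be real, odd and analytic near $0$. For every sufficiently small $\xi_0>0$ we have
\begin{equation}\label{eq:osc}\tag{A.1}
\sup_{s,t\in\R,\ 0<\xi_1<\xi_0}\ \Big|\int_{\xi_1<|\xi|<\xi_0}e^{i(s\xi+t\phi(\xi))}\,\frac{d\xi}{\xi}\Big|<\infty .
\end{equation}
This is a standard estimate, and we recall the proof. Absorb the linear part of $\phi$ into $s$. If nothing remains, \eqref{eq:osc} is the boundedness of Dirichlet's integral. Otherwise $|\phi|\asymp|\xi|^n$ and $|\phi''|\asymp|\xi|^{n-2}$ on $|\xi|\le\xi_0$, for some $n\ge3$. On $|\xi|\le|t|^{-1/n}$, replacing $e^{it\phi}$ by $1$ costs $O(1)$ and again leaves Dirichlet's integral. On a dyadic piece $|\xi|\asymp r\ge|t|^{-1/n}$, van der Corput's lemma \cite[Ch.~VIII]{Stein} gives the bound $C(|t|r^n)^{-1/2}$. These bounds sum to $O(1)$.

\end{document}
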